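\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\ord}{ord}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\mathscr D}
\newcommand{\oo}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\BM}{\mathbb M}
\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
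\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bu}{\bar{\mathfrak u}}
\newcommand{\R}{\mathsf R}
\newcommand{\rs}{_{rs}}
\newcommand{\la}{\lambda}
\newcommand{\hc}{\mathrm{hc}}

\begin{document}
\title{Differential operators on $G/U_P$ and the parabolic Gelfand--Graev action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complex connected reductive group and $P=LU_P$ a parabolic subgroup. We express the algebra $\dd(G/U_P)$ of differential operators as a quantum Hamiltonian reduction of the algebras of Whittaker differential operators of $G$ and $L$. It therefore depends only on $L$, and $N_G(L)/L$ acts on it. For a Borel subgroup of an adjoint group this is a theorem of Ginzburg and Kazhdan.

We also prove, for all $G$ and $P$, that $\C[T^*(G/U_P)]$ is finitely generated and that its spectrum has terminal symplectic singularities. We deduce that every symbol on $G/U_P$ lifts to a differential operator and that $\dd(G/U_P)$ is a simple noetherian domain.
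\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{}
Let $G$ be a complex connected reductive group with maximal torus $T$ and opposite maximal unipotent subgroups $U,\bar U$. We regard $\UU\g$ as the algebra of left invariant differential operators on $G$ and write $Z\g$ for its center. Given a nondegenerate character $\psi$ of $\bu$, put $\bu^\psi=\{y-\psi(y)\mid y\in\bu\}$ and let
\[\W_G=\big(\dd(G)/\dd(G)\bu^\psi\big)^{\bar U}\]
be the algebra of Whittaker differential operators. It contains $Z\g$, and $G$ acts on it by left translations. For $G$ semisimple of adjoint type, Ginzburg and Kazhdan \cite{GK} proved that
\[\dd(G/U)\cong\big(\dd(T)\otimes_{Z\g}\W_G\big)^{Z\g}.\]
This explains the Gelfand--Graev action of the Weyl group on $\dd(G/U)$: it comes from the factor $\dd(T)$.

We extend this result to all reductive groups and all parabolic subgroups. Let $L\subset G$ be a Levi subgroup and $\gamma_L:Z\g\to Z\fl$ the normalized Harish-Chandra homomorphism, which involves no choice of parabolic. Define
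\[\R(G,L)=\big(\W_L\otimes_{Z\g}\W_G\big)^{Z\g}.\]
Here $Z\g$ maps to $\W_L$ through $\gamma_L$, and the superscript denotes the elements $m$ with $zm=mz$ for all $z\in Z\g$. Evaluation at $1\otimes1$ identifies $\R(G,L)$ with the endomorphisms of the $(\W_L,\W_G)$-bimodule $\W_L\otimes_{Z\g}\W_G$, and this defines the product.

\begin{thm}\label{main}
For every connected reductive group $G$ and every parabolic subgroup $P=LU_P$, there is a $G\times L$-equivariant algebra isomorphism
\[\dd(G/U_P)\ \cong\ \big(\W_L\otimes_{Z\g}\W_G\big)^{Z\g}.\]
\end{thm}

The right hand side does not mention $P$, and we obtain a parabolic Gelfand--Graev action.

\begin{cor}\label{GG}
{\rm(i)} If $P$ and $Q$ have a common Levi factor $L$, then $\dd(G/U_P)\cong\dd(G/U_Q)$ as $G\times L$-algebras.

{\rm(ii)} The group $N_G(L)/L$ acts faithfully on $\dd(G/U_P)$ by algebra automorphisms commuting with $G$. The $L$-action extends to $L\rtimes(N_G(L)/L)$, where $N_G(L)/L$ acts on $L$ by pinned automorphisms.
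\end{cor}

\subsection{}
The proof in \cite{GK} relies on the equality $\gr\dd(G/U)=\C[T^*(G/U)]$, due to Ginzburg and Riche \cite{GR}. Our proof of the parabolic version of this equality goes through the geometry of the affine closure of the cotangent bundle.

\begin{thm}\label{sing}
For all $G$ and $P$, the algebra $\C[T^*(G/U_P)]$ is finitely generated, and its spectrum has terminal symplectic singularities.
\end{thm}

\begin{thm}\label{structure}
For all $G$ and $P$:

{\rm(i)} the symbol map $\gr\dd(G/U_P)\to\C[T^*(G/U_P)]$ is an isomorphism;

{\rm(ii)} $\dd(G/U_P)$ is a finitely generated simple noetherian domain.
\end{thm}

Finite generation and symplectic singularities were expected in the theory of partial implosions \cite{DHK,BDGHZ}. Fu and Liu showed that they are equivalent to a certain projective bundle on $G/B$ being of Fano type \cite[Theorem 1.6]{FL}. Thus Theorem \ref{sing} proves their Conjecture 1.7.

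\subsection{Earlier work}
The closest result to Theorem \ref{main} is its quasi-classical counterpart, proved by Gannon \cite{Ga2}. We reprove the form we need as Lemma \ref{descent}. The case $L=G$ of Theorem \ref{main} is a version of the full faithfulness of the Kostant--Whittaker functor \cite{BF}. Macerato, Wei and Yu \cite{MWY} describe a related algebra, that of partially Whittaker differential operators on $G/U$, through the affine Grassmannian.

For $P=B$, finite generation in Theorem \ref{sing} is due to \cite{GR}. Symplectic singularities were conjectured in \cite{GK}, and were proved, with terminality, by Jia \cite{J} for $SL_n$ and by Gannon \cite{Ga1} in general. For arbitrary $P$, finite generation and symplectic singularities were known for $SL_n$ and $GL_n$, where Gannon and Webster \cite{GW} identify the variety with a Coulomb branch. Fu and Liu \cite{FL} treat quasi-affine horospherical spaces.

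For $P=B$, Theorem \ref{structure}(ii) is contained in \cite{BBP,LS}. Hsu \cite{Hs} studies similar questions for the different spaces $G/[P,P]$, with $P$ maximal.

We borrow several ideas. The Miura bimodule and the final filtration argument are adapted from \cite{GK}. Comparing a cotangent bundle with that of a horospherical space goes back to Knop \cite{Kn}. The minimal model program is applied to horospherical spaces in \cite{FL}, and Bellamy \cite{Bel} obtains symplectic singularities from a birational morphism to a known symplectic variety. Our proof of simplicity follows the pattern of \cite{BBP,LS} and uses the splitting argument of \cite{BB}.

\subsection{Layout of the paper}
In Section 2 we map $T^*(G/U_P)$ birationally to a finite quotient of the affine closure of a horospherical cotangent bundle. In Section 3 we deduce Theorem \ref{sing}. Section 4 gives a general criterion for lifting symbols, which yields Theorem \ref{structure}(i). In Section 5 we construct the map of Theorem \ref{main}. The remaining proofs are in Section 6.

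\section{Geometry of $G/U_P$}

\subsection{}\label{setup}
Choose $T\subset L$ and a Borel subgroup $B=TU\subset P$, with opposite $\bar B=T\bar U$. A subscript $L$ on one of these groups denotes its intersection with $L$, and $W_L$ is the Weyl group of $L$. We write $p\mapsto p_L$ for the projections $P\to L$ and $\fp\to\fl$. An invariant form identifies $\g,\fl,\ft$ with their duals. Let $e\in\fu$ be a sum of simple root vectors. We take $\psi=(e,-)$; its restriction to $\bu_L$ is the nondegenerate character $(e_L,-)$.

Put $K=G\times L$ and $X=G/U_P$. Embed $P$ in $K$ by $p\mapsto(p,p_L)$, so that $X=K/P$. The annihilator of $\fp$ in $\fk$ is $\{(x,-x_L)\mid x\in\fp\}$, whence
\[T^*X=K\times_P\fp.\]
The variety $X$ is quasi-affine and has a $G$-invariant volume form.

Let $\fc=\fl/\!/L=\ft/W_L$. The map $\fp\to\fl\to\fc$ is flat with irreducible fibers \cite{Ko1}, and it induces a map $T^*X\to\fc$. The function $\delta(x)=\det(\ad x|_{\fu_P})$ on $\fl$ descends to $\fc$. If $\delta(x)\ne0$, then $U_P$ acts simply transitively on $x+\fu_P$. Hence
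\begin{equation}\label{affine}
T^*X\cap\{\delta\ne0\}\ \cong\ G\times\{x\in\fl\mid\delta(x)\ne0\}\quad\text{is affine.}
\end{equation}
The subscript $rs$ denotes the locus over which no root of $G$ vanishes. We have $\fp\rs=P\times_{N_L(T)}\ft\rs$, so
\begin{equation}\label{rsX}
(T^*X)\rs=(K\times\ft\rs)/N_L(T).
\end{equation}

\subsection{}
Let $\fs=e+\bar\fb_L=\fp\cap(e+\bar\fb)$. It is $\bar U_L$-stable and projects isomorphically to $e_L+\bar\fb_L$. By Kostant's theorem \cite{Ko2} for $L$, the map $\fs\to\fc$ is a trivial $\bar U_L$-torsor.

\begin{lem}\label{slice}
The action map $P\times\fs\to\fp$ is smooth. Its image contains $\fp\rs$, and the complement of the image has codimension $\ge2$.
\end{lem}
\begin{proof}
Smoothness means that $[\fp,x]+\bar\fb_L=\fp$ for all $x\in\fs$. This holds at $x=e$ because $[\fb,e]=\fu$. It holds everywhere because the action of $\C^\times$ by $x\mapsto s^2\Ad(2\rho^\vee(s^{-1}))x$ contracts $\fs$ to $e$.

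The image is open, $P$-stable, and meets each fiber of $\fp\to\fc$. These fibers are irreducible, and over $\fc\rs$ they are single $P$-orbits. The remaining assertions follow.
\end{proof}

For $f\in\C[\g]^G$ and $x\in\fp$, the gradient $\nabla f(x)$ lies in $\fp\subset\fk$. Let $\xi_f$ be the vector field on $K\times\fp$ whose value at $(k,x)$ is the left invariant vector field $\nabla f(x)$ on $K$. It is tangent to $K\times\fs$.

\begin{lem}[cf.\ \cite{Ga2}]\label{descent}
Restriction identifies $\C[T^*X]=\C[K\times\fp]^P$ with the space of $\bar U_L$-invariant functions on $K\times\fs$ killed by all $\xi_f$.
\end{lem}
\begin{proof}
By Lemma \ref{slice}, the map $K\times\fs\to T^*X$ is smooth, and its image contains $(T^*X)\rs$ and meets every divisor. So restriction is injective. The $\xi_f$ are tangent to $P$-orbits, so its image lies in the stated space.

Conversely, let $\varphi$ lie in that space. For $x\in\fs\rs$ the stabilizer $P_x$ is a maximal torus, whose Lie algebra is spanned by the $\nabla f(x)$. An element of $P$ that carries $x$ into $\fs$ belongs to $\bar U_LP_x$, since $\fs/\bar U_L=\fc$. Thus $\varphi$ is constant on the fibers of $K\times\fs\rs\to(T^*X)\rs$ and descends to $(T^*X)\rs$. The resulting function has no poles on $T^*X$, because its pull-back $\varphi$ has none.
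\end{proof}

\subsection{A horospherical space}\label{horo}
Let $H=B\times_TB_L\subset K$ and $X'=K/H$. Then
\[T^*X'=K\times_H(\fb\times_\ft\fb_L).\]
The torus $(B\times B_L)/H\cong T$ acts freely on $T^*X'$. Up to sign, its moment map is the projection $\pi:T^*X'\to\ft$, which is smooth with irreducible fibers. We have
\[(T^*X')\rs=(K\times\ft\rs)/T,\]
where $T$ is embedded diagonally. By \eqref{rsX}, this is a Galois cover of $(T^*X)\rs$ with group $W_L$. The action is $w[k,h]=[k(n,n),wh]$, where $n\in N_L(T)$ represents $w^{-1}$.

The cover is compatible with the symplectic forms. Indeed, both Liouville forms pull back to the restriction of the Liouville form of $T^*K$ to $K\times\{(h,-h)\}$. We denote both symplectic forms by $\omega$.

\begin{prop}\label{Waction}
The group $W_L$ preserves the subalgebra $\C[T^*X']\subset\C[(T^*X')\rs]$, and
\[\C[T^*X']^{W_L}\subset\C[T^*X].\]
\end{prop}
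\begin{proof}
Define $\sigma:K\times T\times\ft\to T^*X'$ by
\[\sigma(g,l,t,h)=\big[(g,lt),\ (e+h,\ \Ad t^{-1}(e_L+h))\big].\]
By Lemma \ref{slice} for Borel subgroups, the action maps $B\times(e+\ft)\to\fb$ and $B_L\times(e_L+\ft)\to\fb_L$ are smooth. After pull-back to $K\times(\fb\times_\ft\fb_L)$, the map $\sigma$ becomes their fiber product over $\ft$, multiplied by $K$. So $\sigma$ is smooth. Its image meets every fiber of $\pi$, hence every divisor lying over a root hyperplane.

For $h\in\ft\rs$, let $u(h)\in U$ be the element with $\Ad u(h)\,h=e+h$. Then
\[\sigma(g,l,t,h)=[(g\,u(h),\ l\,u(h)_L\,t),\,h].\]
Fix $w\in W_L$. Since $\fs\to\fc$ is a $\bar U_L$-torsor, there is a morphism $c:\ft\to\bar U_L$ with $\Ad c(h)(e+wh)=e+h$. Put
\[\tilde w(g,l,t,h)=(g\,c(h),\ l\,c(h),\ w(t),\ wh).\]
For $h\in\ft\rs$ the element $n=u(h)^{-1}c(h)u(wh)$ carries $wh$ to $h$. So it lies in $N_L(T)$ and represents $w^{-1}$. In particular $n=n_L=u(h)_L^{-1}c(h)u(wh)_L$, and $n\,w(t)=tn$. It follows that $\sigma\tilde w=w\sigma$ over $\ft\rs$.

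If $F\in\C[T^*X']$, the function $\sigma^*w^*F=\tilde w^*\sigma^*F$ is therefore regular. So $w^*F$ has no pole over any root hyperplane, which proves the first assertion.

For the second, consider $K\times_B\fb$. It maps to $T^*X'$ by $x\mapsto(x,x_L)$, and this is an isomorphism over $\ft\rs$. It also maps properly onto $T^*X$, extending the Galois cover. An invariant function $F\in\C[T^*X']$ is thus a rational function on $T^*X$ whose pull-back under a proper surjection is regular. Since $T^*X$ is normal, $F$ is regular.
\end{proof}

\section{The affine closure}

\subsection{}
Suppose the smooth locus of a normal variety $V$ has a nowhere vanishing top form $\Omega$. For a divisorial valuation $v$, put $a(v)=1+\ord_v\Omega$. Then $V$ is canonical if $a(v)\ge1$ for all $v$ centered on $V$. It is terminal if, in addition, equality holds only for prime divisors of $V$. Canonical varieties are Cohen--Macaulay \cite[Theorem 5.22]{KM}. We use the following results.

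\begin{enumerate}
\item[(F1)] Let $V$ be $\mathbb Q$-factorial and canonical, with $K_V\sim0$, and projective and birational over an affine variety. For any divisors $D_1,\dots,D_k$, the algebra $\bigoplus_{m\in\mathbb N^k}\Gamma(V,\oo(\sum m_iD_i))$ is finitely generated \cite[Corollaries 1.1.9, 1.3.2]{BCHM}. These corollaries apply because for $A$ ample there is an effective $\Delta\sim-A$; then $(V,\epsilon\Delta)$ is klt and $-(K_V+\epsilon\Delta)$ is ample for small $\epsilon>0$.
\item[(F2)] Let $V$ be canonical and quasi-projective. Any finite set of exceptional valuations with $a(v)=1$ is the set of exceptional divisors of a projective birational morphism from a $\mathbb Q$-factorial variety \cite[Corollary 1.4.3]{BCHM}.
\item[(F3)] Differential forms on the smooth loci of klt varieties have a functorial pull-back under arbitrary morphisms, extending the usual one \cite{Ke}. In particular, a canonical variety with a symplectic form on its smooth locus has symplectic singularities in the sense of \cite{Be}.
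\item[(F4)] A variety with terminal symplectic singularities is smooth outside codimension $\ge4$; see \cite{Na}, \cite{Kal}.
\end{enumerate}

Recall also that if an open subset of a normal affine variety has the same regular functions, then its complement has codimension $\ge2$.

\begin{lem}\label{center}
Let $(V,\omega)$ have symplectic singularities, and let $\Omega$ be the top power of $\omega$. If $v$ is centered on $V$ and $a(v)=1$, then its center has codimension $\le2$.
\end{lem}
\begin{proof}
Realize $v$ by a divisor $E$ on a resolution. The pull-back of $\omega$ is nondegenerate at a general point of $E$, so its restriction to $E$ has rank $\dim V-2$. By (F3), this restriction is generically pulled back from the center of $v$.
\end{proof}

\begin{lem}\label{torsor}
Let $Z$ be a smooth variety with a projective morphism to an affine scheme $Z_0$ of finite type. Assume that the morphism is an isomorphism over an open subset of $Z_0$, whose preimage $Z^\circ$ has complement of codimension $\ge2$ in $Z$. Let $\mathcal T\to Z$ be a $T$-torsor with a $T$-invariant nowhere vanishing top form $\Omega$.

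Then $\C[\mathcal T]$ is finitely generated. The variety $V=\Spec\C[\mathcal T]$ is terminal and contains $\mathcal T|_{Z^\circ}$ as an open subset with complement of codimension $\ge2$.
\end{lem}
\begin{proof}
The form $\Omega$ trivializes $K_Z$. We have $\C[\mathcal T]=\bigoplus_\mu\Gamma(Z,\mathcal L_\mu)$, where $\mu$ runs over the characters of $T$ and the $\mathcal L_\mu$ are line bundles. This algebra is finitely generated by (F1). The map $\mathcal T\to Z_0$ is affine over the image of $Z^\circ$, so $\mathcal T|_{Z^\circ}$ is open in $V$, and it has the same functions. Also, each $\mathcal L_\mu$ is generated over $Z^\circ$ by its global sections, since $Z_0$ is affine.

Terminality can be tested on a $T$-equivariant resolution. So let $v$ be a $T$-invariant divisorial valuation centered on $V$. Its restriction $v_0$ to $\C(Z)$ has a center on $Z$, by properness. Trivialize $\mathcal T$ near the generic point of that center. By $T$-invariance, there is a cocharacter $\eta$ such that
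\[v\Big(\sum f_\mu t^\mu\Big)=\min_\mu\big(v_0(f_\mu)+\langle\eta,\mu\rangle\big),\qquad f_\mu\in\C(Z).\]
If the center of $v_0$ meets $Z^\circ$, each $\mathcal L_\mu$ has a global section $f_\mu t^\mu$ with $v_0(f_\mu)=0$. Then $\langle\eta,\mu\rangle\ge0$ for all $\mu$, so $\eta=0$.

In particular $v_0$ is nontrivial. Thus $v_0=m\ord_D$ for an integer $m\ge1$ and a divisor $D$ over $Z$. Let $u$ be a local equation of $D$ on a smooth model. The valuation $v$ is monomial in $u$ and the coordinates of $T$, and $\Omega$ is $u^{a_Z(D)}$ times a generator of the logarithmic top forms. Hence $a(v)=m\,a_Z(D)\ge1$.

If equality holds, then $m=1$ and $D$ is a prime divisor of the smooth variety $Z$. It meets $Z^\circ$, so $\eta=0$, and $v$ is the preimage of $D$ in $\mathcal T|_{Z^\circ}\subset V$.
\end{proof}

\subsection{Proof of Theorem \ref{sing}}
Let $\Omega$ be the top power of $\omega$.

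\emph{Step 1: the horospherical variety.} The variety $T^*X'$ is a $T$-torsor over
\[Z=(G\times_B\fb)\times_\ft(L\times_{B_L}\fb_L).\]
The map $Z\to\g\times_{\g/\!/G}\ft\times_\fc\fl$ is projective. By Kostant's description of the Grothendieck--Springer map \cite{Ko1}, it is an isomorphism over the locus where the elements of $\g$ and $\fl$ are both regular. The preimage $Z^\circ$ of this locus contains $Z\rs$ and meets each of the irreducible fibers of the smooth map $Z\to\ft$. So its complement has codimension $\ge2$.

By Lemma \ref{torsor} and (F3), $Y'=\Spec\C[T^*X']$ is a variety with terminal symplectic singularities. The map $\pi$ extends to $Y'$ and is smooth outside codimension $\ge2$.

By Proposition \ref{Waction}, $W_L$ acts on $Y'$ and preserves $\omega$. So no nontrivial element fixes a divisor pointwise. The quotient $Y_1=Y'/W_L$ is therefore klt \cite[Proposition 5.20]{KM}. Since $\Omega$ trivializes its canonical class, $Y_1$ is canonical and symplectic. The same proposition gives a birational morphism
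\[T^*X\longrightarrow Y_1\]
over $\fc$, compatible with $\omega$.

\emph{Step 2: finite generation.} Every prime divisor of $T^*X$ has $a(v)=1$. Use (F2) to extract the finitely many that are contracted in $Y_1$. We get a projective birational morphism $\widehat Y\to Y_1$, with $\widehat Y$ canonical and $\mathbb Q$-factorial and $K_{\widehat Y}\sim0$. Every prime divisor of $T^*X$ is a prime divisor of $\widehat Y$. Let $D$ be the sum of the finitely many other prime divisors of $\widehat Y$. By normality,
\[\C[T^*X]=\bigcup_{m\ge0}\Gamma(\widehat Y,\oo(mD)).\]
This is a quotient of $\bigoplus_m\Gamma(\widehat Y,\oo(mD))$, which is finitely generated by (F1).

\emph{Step 3: symplectic singularities.} Put $Y=\Spec\C[T^*X]$. It contains the quasi-affine variety $T^*X$ as an open subset with complement of codimension $\ge2$. So $\omega$ is symplectic on the smooth locus of $Y$. A valuation centered on $Y$ is also centered on $Y_1$, and hence has $a(v)\ge1$. Thus $Y$ is canonical, and symplectic by (F3).

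\emph{Step 4: terminality.} Suppose that $a(v)=1$ and that the center of $v$ on $Y$ has codimension $\ge2$. By Lemma \ref{center}, its center $F$ on $Y_1$ has codimension exactly $2$. It lies in the singular locus, because smooth varieties are terminal.

Let $F'\subset Y'$ be a component of the preimage of $F$. By (F4), $Y'$ is smooth at a general point $y\in F'$. So some $w\ne1$ in $W_L$ fixes $F'$ pointwise. Near $y$, the variety $F'$ is the fixed locus of $w$, and is therefore a symplectic submanifold.

Let $S$ be the closure of $\pi(F')$ in $\ft$. We claim that $S$ has codimension $\le1$. Otherwise $\pi^{-1}(S)$ contains no divisor, so $F'$ is one of its components and is $T$-stable. The restriction of $\pi$ is a moment map for $F'$, of rank $\le\dim T-2$. Hence a two-dimensional subtorus acts trivially on $F'$. This subtorus acts faithfully on $Y'$, so it acts faithfully on the symplectic normal plane to $F'$ at $y$. This is impossible, as $SL_2$ has rank one.

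Since $S\subset\ft^w$, the element $w$ is the reflection in a root of $L$, and $S$ is the corresponding hyperplane. No root of $\fu_P$ vanishes on $S$, so the center of $v$ on $Y$ meets $\{\delta\ne0\}$. By \eqref{affine}, this open subset of $Y$ is contained in $T^*X$ and is smooth. This contradicts $a(v)=1$. \qed

\section{Lifting symbols}

\begin{prop}\label{lift}
Let $X$ be a smooth quasi-affine variety with a nowhere vanishing top form and an action of a reductive group $K$. Assume that $Y=\Spec\C[T^*X]$ is of finite type, Cohen--Macaulay, and smooth outside codimension $\ge4$. If $H^1(T^*X,\oo)^K=0$, then $\gr\dd(X)=\C[T^*X]$.
\end{prop}
\begin{proof}
Put $R=\C[T^*X]$ and $\mathsf H=H^1(T^*X,\oo)$. Both are graded by the Euler vector field $\mathrm{Eu}$. Let $Y^s$ be the smooth locus of $Y$, a symplectic variety, and let $j:T^*X\to Y^s$ be the inclusion. The sheaf $\mathcal M=R^1j_*\oo$ is a $\dd$-module on $Y^s$. It is the restriction of the quasi-coherent sheaf on $Y$ attached to $\mathsf H$. Our assumptions give $H^1(Y^s,\oo)=H^2(Y^s,\oo)=0$. Since $j_*\oo=\oo$, the Leray spectral sequence yields
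\begin{equation}\label{HM}
\mathsf H=\Gamma(Y^s,\mathcal M).
\end{equation}

Let $\dd_\hbar=\bigoplus_i\hbar^i\dd_{X,\le i}$ be the Rees sheaf. We show by induction on $n$ that $\Gamma(X,\dd_\hbar/\hbar^n)\to R$ is onto. This suffices, since the degree $i$ part of $\dd_\hbar/\hbar^{i+1}$ is $\dd_{X,\le i}$.

For $n=2$, use the transposition $A\mapsto A^t$ defined by the volume form. If $A$ is a local lift of a symbol of degree $i$, then $\frac12(A+(-1)^iA^t)$ modulo $\dd_{X,\le i-2}$ does not depend on $A$. These local sections glue.

Assume the assertion for some $n\ge2$. Then $\Gamma(\dd_\hbar/\hbar^n)\to\Gamma(\dd_\hbar/\hbar^{n-1})$ is onto. Consider the connecting map $\Gamma(\dd_\hbar/\hbar^n)\to\mathsf H$ that obstructs lifting modulo $\hbar^{n+1}$. By the surjectivity just noted, it kills $\hbar\,\Gamma(\dd_\hbar/\hbar^{n-1})$. So it descends to a $K$-equivariant map
\[o:R\to\mathsf H\]
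of degree $-n$. We must show that $o=0$.

Both the product and the bracket $\hbar^{-1}[-,-]$ are defined on $\dd_\hbar/\hbar^{n+1}$. Applying them to local lifts gives
\[o(fg)=f\,o(g)+g\,o(f),\qquad o(\{f,g\})=\zeta_f\,o(g)-\zeta_g\,o(f),\]
where $\zeta_f=\{f,-\}$. By the first identity, there is a unique $\mathcal M$-valued $1$-form $\alpha$ on $Y^s$ with $\alpha(\zeta_f)=o(f)$. The second identity says that $d\alpha=0$.

If $f$ has degree $i$, then $\zeta_f$ has degree $i-1$ and $o(f)$ has degree $i-n$. So $\alpha$ has degree $1-n$, and Cartan's formula gives
\[(1-n)\alpha=d\big(\alpha(\mathrm{Eu})\big).\]
By \eqref{HM}, $\alpha(\mathrm{Eu})$ is an element of $\mathsf H$. It is $K$-invariant, so it is zero. As $n\ne1$, we get $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}(i)]
By Theorem \ref{sing} and (F4), it remains to check the cohomological hypothesis for $X=G/U_P$. The map $T^*X\to G\times_P\fp$ is an $L$-torsor, so
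\[H^1(T^*X,\oo)^L=H^1(G\times_P\fp,\oo).\]
The variety $G\times_P\fp$ has trivial canonical bundle, and is projective and generically finite over $\g$. The last group therefore vanishes by the Grauert--Riemenschneider theorem.
\end{proof}

\section{The Miura bimodule}

\subsection{}\label{miura}
For a connected reductive group $M$, put $Q_M=\UU\fm/\UU\fm\,\bu_M^\psi$, and let $\Wh(E)$ be the subspace of an $\fm$-module $E$ killed by $\bu_M^\psi$. We use the theorem of Kostant and Skryabin \cite{Ko2}, \cite[Theorem 6.1]{GG}. It states that $\Wh$ and $Q_M\otimes_{Z\fm}-$ are inverse equivalences between $\fm$-modules with locally nilpotent $\bu_M^\psi$-action and $Z\fm$-modules. In particular,
\begin{equation}\label{skr}
\dd(M)/\dd(M)\bu_M^\psi=Q_M\otimes_{Z\fm}\W_M,\qquad(\W_M)^M=Z\fm.
\end{equation}

Let $\hc:Z\g\to Z\fl$ be defined by $z-\hc(z)\in\fu_P\,\UU\g$. It differs from $\gamma_L$ by the automorphism $\xi\mapsto\xi+\chi(\xi)$ of $\UU\fl$, for a character $\chi$ of $\fl$. This automorphism extends to $\dd(L)$ by fixing all functions. The extension commutes with translations and fixes $\bu_L$, so it descends to $\W_L$. We may therefore compute $\R(G,L)$ with $\hc$ in place of $\gamma_L$, and we do so through \S\ref{pfmain}.

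Following \cite{GK}, define
\[\BM_0=\dd(L)\otimes_{\UU\fp}\dd(G),\qquad\BM=\BM_0/\BM_0\bu^\psi.\]
Thus $\BM_0$ is a $(\dd(L),\dd(G))$-bimodule and $\BM$ is a $(\dd(L),\W_G)$-bimodule. The group $K$ acts on both by left translations. The adjoint action $m\mapsto\xi m-m\xi$ of $\fp$ on $\BM_0$ integrates to $P$. Evaluation at $1\otimes1$ identifies the algebra of bimodule endomorphisms $\End(\BM_0)$ with $\BM_0^P$.

Transposition on $\dd(L)$ identifies $\BM_0$ with the right $\dd(K)$-module $\dd(K)/\fp\,\dd(K)$. Transposing on $K$ and then on $X$ gives $K$-equivariant algebra isomorphisms
\begin{equation}\label{End}
\End(\BM_0)\ \cong\ \big((\dd(K)/\dd(K)\fp)^P\big)^{op}\ =\ \dd(X)^{op}\ \cong\ \dd(X).
\end{equation}
They respect the order filtrations. We have $\gr\BM_0=\C[K\times\fp]$, and the symbol map of $\dd(X)$ becomes the map $\gr(\BM_0^P)\to\C[K\times\fp]^P$.

\begin{lem}\label{Wh}
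For the left action of $\fl$, we have $\Wh(\BM)=\W_L\otimes_{Z\g}\W_G$ as $(\W_L,\W_G)$-bimodules.
\end{lem}
\begin{proof}
The PBW theorem gives $Q_G/\fu_PQ_G=Q_L$, with $Z\g$ acting through $\hc$. Using \eqref{skr} twice, we find
\[\BM=\dd(L)\otimes_{\UU\fp}Q_G\otimes_{Z\g}\W_G=\dd(L)\otimes_{\UU\fl}Q_L\otimes_{Z\g}\W_G=Q_L\otimes_{Z\fl}(\W_L\otimes_{Z\g}\W_G).\]
Now apply $\Wh$.
\end{proof}

An endomorphism of $\BM_0$ induces endomorphisms of $\BM$ and of $\Wh(\BM)$. We obtain a $K$-equivariant algebra homomorphism
\begin{equation}\label{kappa}
\kappa:\dd(X)\longrightarrow\R(G,L)=\{m\in\BM\mid\bu_L^\psi m=0,\ \hc(z)m=mz\ \ \forall z\in Z\g\}.
\end{equation}
As a linear map, $\kappa$ is the projection $\BM_0^P\to\BM$.

\subsection{}
Let $\BM_{0,\le i}(j)$ be the space of elements of order $\le i$ and weight $j$ for the adjoint action of $2\rho^\vee\in\ft$. The Kazhdan filtration is
\[F_n\BM_0=\sum_{2i+j\le n}\BM_{0,\le i}(j).\]
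Its associated graded space is again $\C[K\times\fp]$. Give $\BM$ the quotient filtration.

\begin{lem}\label{kazh}
{\rm(i)} We have $\gr\BM=\C[K\times\fs]$, and $\gr\BM_0\to\gr\BM$ is restriction of functions. The filtration is bounded below on each $K$-isotypic component of $\BM$.

{\rm(ii)} The symbol of any element of $\R(G,L)\subset\BM$ is $\bar U_L$-invariant and is killed by all $\xi_f$.
\end{lem}
\begin{proof}
(i) By PBW, $\BM_0=\BM'\otimes\UU\bu$, where $\BM'=\C[L]\otimes\UU\fb_L\otimes\C[G]$. This is compatible with orders and weights. The projection to $\BM\cong\BM'$ is $\mathrm{id}\otimes\psi$. The character $\psi:\UU\bu\to\C$ is filtered, because simple root vectors of $\bu$ have degree $0$ and $\psi$ kills the other root vectors. Its associated graded map is evaluation at $e$. This gives the first assertion. The second holds because the root and Cartan vectors of $\fb_L$ have positive degree, and isotypic components of $\C[K]$ are finite dimensional.

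(ii) Let $y\in\bu_L$ have weight $-k$. Left multiplication by $y-\psi(y)$ on $\BM$ is induced by $\ad y$ on $\BM_0$. It is filtered of degree $-k$, and its associated graded operator is the action of $y$ on $\C[K\times\fs]$. This proves $\bar U_L$-invariance.

Next let $z\in Z\g$ have order $d$ and symbol $f$. On $\BM_0=\dd(K)/\fp\,\dd(K)$, the operator $m\mapsto mz-\hc(z)m$ is right multiplication by $\tilde z=z-\hc(z)^t$. This element is central in $\UU\fk$ and lies in $\fp\,\UU\fk$. So the operator is induced by the commutator with $\tilde z$. It preserves weights and raises order by at most $d-1$.

Its associated graded operator is, up to sign, the Hamiltonian vector field of the symbol $\tilde f$ of $\tilde z$. Since $\tilde f$ is an invariant function on $\fk^*$, this is the left invariant vector field on $K$ given by $d\tilde f$. At a point $(x,-x_L)$, the element $d\tilde f$ lies in $\fp$, because $\tilde f$ vanishes on the annihilator of $\fp$. Its $\g$-component is $\nabla f(x)$. So the vector field is $\xi_f$.

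The operator descends to $\BM$, is filtered of degree $2d-2$, and kills $\R(G,L)$. Hence $\xi_f$ kills the symbols of elements of $\R(G,L)$.
\end{proof}

\section{Proofs of main results}

\subsection{Proof of Theorem \ref{main}}\label{pfmain}
Let $A\in\dd(X)=\BM_0^P$ have order $i$ and symbol $\Phi\ne0$. It has weight zero, so $\kappa(A)\in F_{2i}\BM$, and the class of $\kappa(A)$ in $\gr_{2i}\BM$ is $\Phi|_{K\times\fs}$. This is nonzero by Lemma \ref{descent}. Thus $\kappa$ is injective.

Let $m\in\R(G,L)$ be a nonzero element of a $K$-isotypic component, of degree $n$. By Lemmas \ref{kazh}(ii) and \ref{descent}, its symbol is the restriction of some $\Phi\in\C[T^*X]$. Restriction is injective and doubles degrees, so $\Phi$ is homogeneous of degree $n/2$. By Theorem \ref{structure}(i), $\Phi$ is the symbol of an operator $A$, which we may take in the same isotypic component. Then $m-\kappa(A)$ has smaller degree than $m$. By Lemma \ref{kazh}(i) this process stops, so $\kappa$ is onto. \qed

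\subsection{Proof of Corollary \ref{GG}}
Any two choices of $(\bar U,\psi)$ are conjugate in $G$. Right translation identifies the resulting algebras $\W_G$, compatibly with left translations and with $Z\g$. The same holds for $L$. So the $K$-algebra $\R(G,L)$ is independent of all choices up to isomorphism, which gives (i).

Each element of $N_G(L)/L$ induces a unique automorphism of $L$ preserving $(B_L,T,e_L)$. This automorphism preserves $\psi|_{\bu_L}$ and fixes $\gamma_L(Z\g)$ pointwise. We obtain an action on $\W_L$, hence on $\R(G,L)$, with the required compatibilities. By \eqref{skr},
\begin{equation}\label{inv}
\R(G,L)^K=Z\fl=\C[\ft^*]^{W_L}.
\end{equation}
The group $N_G(L)/L$ acts faithfully on this subalgebra, which proves (ii). \qed

\subsection{Shift operators}
From now on we use the normalized maps $\gamma_L$ and $\gamma=\gamma_T$, so Weyl groups act linearly on $\UU\ft=\C[\ft^*]$. Put $(\tau_\mu f)(\la)=f(\la+\mu)$.

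For $M=G$ or $L$, let $E_M=\R(M,T)$, the endomorphism algebra of $\dd(T)\otimes_{Z\fm}\W_M$. The decomposition $\dd(T)=\bigoplus t^\mu\UU\ft$ gives a grading $E_M=\bigoplus E_M^\mu$. The Weyl group of $M$ acts on $E_M$ through $\dd(T)$. An element $f\in\UU\ft$ defines the endomorphism $d\otimes b\mapsto df\otimes b$, which we again call $f$. Then
\[(E_M)^M=\UU\ft\subset E_M^0,\qquad xf=(\tau_\mu f)\,x\quad\text{for }x\in E_M^\mu.\]

\begin{lem}[cf.\ \cite{BB,BBP}]\label{shift}
Let $\la\in\ft^*$ and let $\mu$ be a character of $T$. Suppose that $\operatorname{Re}\la$ and $\mu$ lie in a common closed Weyl chamber of $M$. Then there are $x_i\in E_M^\mu$ and $y_i\in E_M^{-\mu}$ such that $b=\sum x_iy_i$ lies in $\UU\ft$ and $b(\la)\ne0$.
\end{lem}
\begin{proof}
Using the Weyl group, we may assume that $\operatorname{Re}\la$ and $\mu$ are antidominant. In this proof $\fb$ and $\fu$ refer to $M$.

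Consider the right module $\mathcal V=\dd(M)/\fu\,\dd(M)$, with endomorphism algebra $\mathcal V^\fu$. Let $\UU\ft$ act on the left, shifted so that $[1]z=\gamma(z)[1]$ for $z\in Z\fm$. An element $x\in\mathcal V^\fu$ of adjoint weight $-\nu$ gives the endomorphism $d\otimes v\mapsto dt^\nu\otimes xv$ of $\dd(T)\otimes_{\UU\ft}\mathcal V$. By \eqref{kappa}, it gives an element of $E_M^\nu$. This construction is multiplicative and is the identity on $\UU\ft$, so we may work in $\mathcal V^\fu$.

Let $V$ be the irreducible $M$-module of lowest weight $\mu$. Choose a weight basis $v_1,\dots,v_n$, of weights $\nu_1,\dots,\nu_n=\mu$, whose initial segments span $\fb$-submodules. Let $v_i^*$ be the dual basis, so $v_n^*$ is a highest weight vector. Define functions
\[x_i(g)=\langle gv_n^*,v_i\rangle,\qquad\varphi_{ij}(g)=\langle v_i^*,gv_j\rangle.\]
Then $x_i\in\mathcal V^\fu$ has weight $-\mu$, and $\sum_ix_i\varphi_{in}=1$.

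Let $\mathcal V_j\subset\mathcal V$ be the $(\UU\ft,\UU\fm)$-subbimodule generated by the classes $[\varphi_{ik}]$ with $k\le j$. Modulo $\mathcal V_{j-1}$, each $[\varphi_{ij}]$ has adjoint weight $\nu_j$ and is killed by the right action of $\fu$. So the right action $r(z)$ of $z\in Z\fm$ on $\mathcal V_j/\mathcal V_{j-1}$ equals the left action of $\tau_{-\nu_j}\gamma(z)$. For any $z_1,\dots,z_{n-1}\in Z\fm$, the operator
\[\Pi=\prod_{j<n}\big(r(z_j)-\tau_{-\nu_j}\gamma(z_j)\big)\]
therefore kills $\mathcal V_{n-1}$. It follows that $y_i=\Pi[\varphi_{in}]$ belongs to $\mathcal V^\fu$; it has weight $\mu$. Moving $x_i$ past $\Pi$ gives
\[\sum_ix_iy_i=\prod_{j<n}\big(\gamma(z_j)-\tau_{\mu-\nu_j}\gamma(z_j)\big).\]
For $j<n$, the weight $\nu_j-\mu$ is a nonzero sum of positive roots. Since $\operatorname{Re}\la$ is antidominant, $\la+\mu-\nu_j$ is not in the Weyl orbit of $\la$. Choose $z_j$ so that $\gamma(z_j)$ separates these two points.
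\end{proof}

\subsection{Proof of Theorem \ref{structure}(ii)}
Put $A=\dd(X)=\R(G,L)$. By Theorems \ref{sing} and \ref{structure}(i), $\gr A$ is a finitely generated commutative domain. So $A$ is a finitely generated noetherian domain.

Let $I\ne0$ be a two-sided ideal. It is $K$-stable, since $\fk$ acts by inner derivations. By \eqref{affine} and \eqref{rsX}, a general fiber of $Y\to\fc$ is a closed $K$-orbit, so it is disjoint from the zero set of $\gr I$. Since $K$ is reductive, we get $(\gr I)^K\ne0$. By \eqref{inv}, $I_0=I\cap Z\fl$ is nonzero. We show that $I_0$ has no zeros on $\ft^*$. This implies $1\in I$.

\emph{Elements of $A$.} Let $E'$ be the endomorphism algebra of the $(\W_L,\dd(T))$-bimodule $\W_L\otimes_{Z\fl}\dd(T)$. It is graded in the same way as $E_L$, and contains $\UU\ft$ acting by $a\otimes d\mapsto a\otimes fd$.

The algebra $\W_L$ consists of the global twisted differential operators on $L/\bar U_L$. Transposition identifies its opposite with the algebra for $-\psi$, and right translation by an element of $T$ identifies the latter with $\W_L$. Thus $\W_L$ has an $L$-equivariant anti-automorphism extending the antipode of $Z\fl$. Together with transposition on $\dd(T)$, this gives a graded $L$-equivariant isomorphism $E'\cong E_L$. On $\UU\ft$ it is $f(\la)\mapsto f(-\la)$.

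The algebra $E'\otimes E_G$ acts on
\[(\W_L\otimes_{Z\fl}\dd(T))\otimes_{\dd(T)}(\dd(T)\otimes_{Z\g}\W_G)=\W_L\otimes_{Z\fl}\dd(T)\otimes_{Z\g}\W_G\]
by $(\W_L,\W_G)$-bimodule maps, compatibly with $K$ and $W_L$. Its subalgebra
\[\mathcal E=\bigoplus_\mu\mathcal E^\mu,\qquad\mathcal E^\mu=(E')^{-\mu}\otimes E_G^\mu,\]
preserves $\W_L\otimes_{Z\fl}\UU\ft\otimes_{Z\g}\W_G$. The $W_L$-invariants of this space are $\W_L\otimes_{Z\g}\W_G$. We obtain a $K$-equivariant algebra map
\[\theta:\mathcal E^{W_L}\to A.\]
Note that $\mathcal E^K=\UU\ft\otimes\UU\ft\subset\mathcal E^0$. On $(\UU\ft\otimes\UU\ft)^{W_L}$, the map $\theta$ is multiplication, with values in $Z\fl$. We embed $\UU\ft$ in $\mathcal E$ as the second factor.

\emph{Moving a zero.} Suppose that $I_0$ vanishes at $\la\in\ft^*$. Choose a Weyl chamber of $G$ whose closure contains $\operatorname{Re}\la$, and a character $\mu$ in its interior. Apply Lemma \ref{shift} to $(G,\la,\mu)$ and to $(L,-\la,-\mu)$. We obtain $x_k\in\mathcal E^\mu$ and $y_k\in\mathcal E^{-\mu}$ such that
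\[\sum_kx_ky_k=b'\otimes b,\qquad b'(\la)b(\la)\ne0.\]
For $f\in I_0$ and $p\in\UU\ft$, consider
\[u=\sum_k\Big(\sum_{w\in W_L}w(x_k)\Big)\,f\,\Big(\sum_{w'\in W_L}w'(y_kp)\Big).\]
Then $\theta(u)\in I$, so its $K$-invariant component lies in $I_0$. Since $\mu$ is regular, the terms of $u$ with $w\ne w'$ have nonzero degree and contribute nothing to that component. The terms with $w=w'$ give
\[\sum_{w\in W_L}w\big((\tau_\mu f)\,b'\,b\,p\big)\ \in\ I_0.\]
Choose $p$ equal to $1$ at $\la$ and to $0$ at the other points of $W_L\la$. Evaluating at $\la$, we find $f(\la+\mu)=0$.

The characters $\mu$ in an open chamber are Zariski dense in $\ft^*$. Hence $f=0$ for every $f\in I_0$, a contradiction. So $I=A$, and $A$ is simple. \qed

\end{document}
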